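\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\sG}{{\mathsf G}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Volumes of moduli spaces of flat cone surfaces]
{Fermionic formula for volumes of moduli spaces\\ of flat cone surfaces and\\ large genus asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

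\begin{abstract}
Veech introduced a natural measure on the moduli space of flat surfaces of genus $g$ with cone angles $2\pi\alpha_1,\dots,2\pi\alpha_n$, and Sauvaget found a recursion which gives the volume for almost all angles. We determine this volume for all angles. For this purpose we rewrite the recursion as one operator identity on a fermionic Fock space and solve it by explicit tau-functions of the KP hierarchy. The volume becomes a one-loop trace integrated over the flux through the loop. We also prove that it is continuous in the angles. As an application we find the large genus asymptotics: under a mild condition on the small angles, the volume is $2/(\pi^2(2g-2+n)\alpha_1\cdots\alpha_n)$ up to a relative error $O(1/g)$, uniformly in $n$ and $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

Volumes of moduli spaces often become simple when the genus is large. For hyperbolic surfaces this was shown by Mirzakhani and Zograf \cite{mz}. For strata of Abelian differentials, Eskin and Okounkov \cite{eo1} computed the volumes using the infinite wedge representation. Their asymptotics were conjectured by Eskin and Zorich \cite{ez}, and proved by Aggarwal \cite{ag1} and by Chen, M\"oller, Sauvaget and Zagier \cite{cmsz}. For quadratic differentials there is a similar conjecture \cite{adgzz}, proved for the principal strata in \cite{ag2}. See \cite{cm} for a recent survey.

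Abelian and quadratic differentials define flat metrics with holonomy in $\{\pm1\}$. The subject of this paper is flat metrics with arbitrary cone angles and arbitrary holonomy. Put
\[
D=2g-2+n>0,\qquad \Delta_{g,n}=\{\alpha\in\bR_{>0}^n:\ |\alpha|=\alpha_1+\cdots+\alpha_n=D\}.
\]
By Troyanov's theorem \cite{tro}, flat surfaces with cone angles $2\pi\alpha_i$ are parametrized up to scale by the whole moduli space $\mathcal M_{g,n}$. Veech \cite{ve} constructed a natural measure on this space. We denote its total mass by $\Vol(\alpha)$; the normalization is fixed in \S\ref{sec-veech}.

For convex spheres the volume is a multiple of Thurston's complex hyperbolic volume \cite{th}, which was computed by McMullen \cite{mc}; see also \cite{kn}, and \cite{gp} for flat tori. The best result in higher genus is due to Sauvaget \cite{sa}. He proved the finiteness of the volumes and expressed them through a function defined by a sum of integrals over graphs, called the flat recursion. His formula holds for almost all $\alpha$, including the rational vectors without integer entries, and he conjectured that it extends by continuity to all $\alpha$. The vertex weights of the recursion were evaluated by Costantini, Sauvaget and Schmitt \cite{css}. The recursion has alternating signs, and its output has to be divided by $\prod_i\sin\pi\alpha_i$, so it does not reveal the size of the volume. To our knowledge, neither a closed formula in all genera nor the large genus asymptotics has been found before.

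We settle these questions. For $n\geq2$ and $\alpha\in\bR^n_{>0}$ with $|\alpha|\in\bZ$, define
\begin{equation}\label{eq-N}
N(\alpha)=-\sum_{p}\int_0^1[u_1^{-1}\cdots u_n^{-1}]\prod_{j=1}^n
\frac{u_{p_j}^{\alpha_{p_j}}}{u_{p_{j+1}}-u_{p_j}}\cdot
\frac{\Gamma(u_{p_j}+\sigma_j)}{\Gamma(u_{p_j}+\sigma_{j-1})}\,d\sigma .
\end{equation}
Here $p$ runs over the permutations of $1,\dots,n$ with $p_1=1$, we set $p_{n+1}=1$, and $\sigma_j$ is the fractional part of $\sigma-\alpha_{p_1}-\cdots-\alpha_{p_j}$. Each factor $u^{\alpha_{p_j}}\Gamma(u+\sigma_j)/\Gamma(u+\sigma_{j-1})$ stands for its Stirling expansion, a Laurent series in $u^{-1}$. The denominators are expanded in the region $|u_1|>\cdots>|u_n|$. The integrand is then an explicit piecewise polynomial.

\begin{Theorem}\label{thm-formula}
If $\alpha\in\Delta_{g,n}$ has no integer entry, then
\begin{equation}\label{eq-main}
\Vol(\alpha)=(-1)^{g-1}\,\frac{4\,(2\pi)^D}{D!}\cdot\frac{N(\alpha)}{\prod_{i=1}^n2\alpha_i\sin\pi\alpha_i}.
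\end{equation}
\end{Theorem}

The next theorem determines the remaining volumes as limits of \eqref{eq-main}, after adding a marked point if $n=1$. It confirms Sauvaget's conjecture wherever the Veech measure is defined. The only excluded case is that of smooth flat tori, whose holonomy is always trivial.

\begin{Theorem}\label{thm-cont}
The function $\Vol$ is finite and continuous on $\Delta_{g,n}$ if $g\neq1$, and on $\Delta_{1,n}\setminus\{(1,\dots,1)\}$.
\end{Theorem}

\begin{Corollary}\label{cor-one}
For flat surfaces of genus $g\geq2$ with a single cone point,
\[
\Vol(2g-1)=\frac{\zeta(2g)}{\pi^2\,g\,(2g-1)}.
\]
\end{Corollary}

Our main application is the analogue of the Eskin--Zorich formula for arbitrary holonomy.

\begin{Theorem}\label{thm-asymp}
Fix $0<\delta\leq\frac12$. Suppose that $\alpha\in\Delta_{g,n}$ has no entry in $(0,\delta)\cup(1-\delta,1)$, and at most $1/\delta$ entries smaller than $1+\delta$. Then, as $g\to\infty$,
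\[
\Vol(\alpha)=\frac{2}{\pi^2\,(2g-2+n)\,\alpha_1\cdots\alpha_n}\Big(1+O\Big(\frac1g\Big)\Big),
\]
where the implied constant depends only on $\delta$. If all $\alpha_i>2$, the last factor is $1-D^{-1}+O(D^{-2})$.
\end{Theorem}

The number of cone points may grow with $g$, and the large angles may be equal or arbitrarily close to multiples of $2\pi$. We do not know whether the condition on the small angles can be weakened to a bound on their number.

Our use of a determinantal formula is motivated by the work of Wang, Yang and Zhou \cite{wyz} on local toric Calabi--Yau threefolds. They write each vertex of a gluing rule as an operator on a single fermionic Fock space, and include all fermion number fluxes through the loop. The graph sum then becomes a trace, and Wick's theorem gives a determinantal formula and a KP tau-function. The flat recursion can also be written on a single Fock space. Its central vertex, with all genera and valences taken together, is the second quantization of one shift operator, and the recursion says that this operator annihilates a Bogoliubov transform of the vacuum. By analogy, we call the variable $\sigma$ in \eqref{eq-N} the flux. A Fourier expansion in the flux produces the factors $\sin\pi\alpha_i$ term by term, and this makes a uniform estimate possible. Theorem \ref{thm-cont} needs a separate geometric argument, which adapts the Delaunay triangulation method of Masur and Smillie \cite{ms}.

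Determinantal formulas have been applied to large genus asymptotics of intersection numbers in \cite{eggl}, and fermionic expressions for integrals over double ramification cycles go back to \cite{bssz}. For the related problems on strata of $k$-differentials, where the holonomy is finite, see \cite{eo2,en,dgy,mp,cgmss}.

In \S\ref{sec-pre} we recall the Veech measure, the flat recursion and the Fock space. In \S\ref{sec-ferm} we solve the recursion. Theorems \ref{thm-formula} and \ref{thm-cont} are proved in \S\ref{sec-cont}, and Theorem \ref{thm-asymp} in \S\ref{sec-asymp}. Finally, \S\ref{sec-eg} treats surfaces with one or two cone points.

\section{Preliminaries}\label{sec-pre}

This section fixes the notation and states the results that we quote.

\subsection{The Veech measure}\label{sec-veech}

Take a geodesic triangulation of a flat surface with vertices at the $n$ labelled cone points. It has $3D$ edges and $2D$ triangles, and we identify its edges with those of the dual graph $\sG$. Draw each triangle in $\bC$. The rotations needed to glue the triangles form a $U(1)$-connection $\rho$ on $\sG$, with holonomy $e^{2\pi\ii\alpha_i}$ around the $i$-th cone point. The gauge classes of such connections form a torus of dimension $2g$, with Haar probability measure $d\rho$.

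The edge vectors $x\in\bC^{3D}$ satisfy one linear closing equation for each triangle, with coefficients of modulus one. Write this system as $\partial_\rho x=0$. For nontrivial $\rho$ it has maximal rank, and we let $\mu_\rho=\boldsymbol\delta(\partial_\rho x)\,dx$, where $\boldsymbol\delta$ is the Dirac distribution.

Call a spanning subgraph $H\subset\sG$ a \emph{frame} if each of its components contains exactly one cycle, called a \emph{root}, and every root has nontrivial holonomy. The $D$ edges outside a frame are coordinates on $\ker\partial_\rho$. Computing the corresponding minor as in \cite{fo} gives
\begin{equation}\label{eq-frame}
\mu_\rho=\prod_{\text{roots }c}|1-\rho(c)|^{-2}\cdot\prod_{e\notin H}d^2x_e .
\end{equation}
The image of $4\,\mu_\rho\,d\rho$ in the space of flat surfaces does not depend on the triangulation \cite{ve}. It is the Veech measure $\nu_\alpha$, and $\Vol(\alpha)$ is the orbifold measure of the set of surfaces of area at most $1$.

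A marked point adds one free coordinate, and $\nu_\alpha$ is homogeneous of degree $D$ in the area. Hence
\begin{equation}\label{eq-marked}
\Vol(\alpha,1)=\frac{D}{D+1}\Vol(\alpha).
\end{equation}

\subsection{The flat recursion}

Let $\varsigma(z)=e^{z/2}-e^{-z/2}$ and $\cS(z)=\varsigma(z)/z$. For $a\in\bR^h$ whose sum $|a|$ is an integer, put
\[
\Phi(a;z)=\exp\Big(\frac{a_1z\cS'(z)}{\cS(z)}\Big)\frac{\prod_{i>1}\cS(a_iz)}{\cS(z)^{|a|+1}},
\qquad A(a)=[z^{|a|+2-h}]\,\Phi(a;z).
\]
Since $\Phi$ is even in $z$, the number $A(a)$ vanishes unless $|a|=2g_0-2+h$ for an integer $g_0\geq0$. The flat recursion defines a function $\fv$ on the simplices $\Delta_{g,n}$ by induction on $D$:
\begin{equation}\label{eq-FR}
\fv(\alpha)=\sum\frac1{\ell!}\int(-\alpha_1)^{\chi-1}A(\alpha_{L_0},-\beta)
\prod_{j=1}^\ell\frac{\beta_{j1}\cdots\beta_{je_j}}{e_j!}\,\fv(\alpha_{L_j},\beta_j)\,d\beta_j .
\end{equation}
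The sum is over $\ell\geq0$, decompositions $\{1,\dots,n\}=L_0\sqcup\cdots\sqcup L_\ell$ with $1\in L_0$, and integers $e_j\geq1$, $g_j\geq0$ for $1\leq j\leq\ell$. The sets $L_1,\dots,L_\ell$ may be empty. The vector $\beta_j\in\bR_{>0}^{e_j}$ is subject to $(\alpha_{L_j},\beta_j)\in\Delta_{g_j,|L_j|+e_j}$, and $d\beta_j=d\beta_{j2}\cdots d\beta_{je_j}$. The integer $\chi=|\alpha_{L_0}|-|\beta|$ is required to be positive. Each term corresponds to a graph with one central vertex, of weight $A$, and $\ell$ outer vertices.

\begin{Theorem}[\cite{sa}, with the formula for $A$ from \cite{css}]\label{thm-sa}
If $\alpha\in\Delta_{g,n}$ is rational and has no integer entry, then
\[
\Vol(\alpha)=(-1)^{g-1+n}\,\frac{4\,(2\pi)^D}{D!}\cdot\frac{\fv(\alpha)}{\prod_{i=1}^n2\sin\pi\alpha_i}.
\]
\end{Theorem}

To illustrate the normalization, consider the double of a triangle with circumradius $r$. Its area is $4r^2\prod_i\sin\pi\alpha_i$, and \eqref{eq-frame} gives $\nu_\alpha=8\pi r\,dr$. Thus $\Vol(\alpha)=\pi/\prod_i\sin\pi\alpha_i$, in agreement with $\fv=1$ on $\Delta_{0,3}$.

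\subsection{Operators on the fermionic Fock space}

Fix an integer $k\geq1$. Let $V$ be the space of formal sums of the monomials
\[
e_s=u^{-s-1/2},\qquad s\in\tfrac1k(\bZ+\tfrac12),
\]
in which $s$ is bounded below. Let $V_+$ be the span of the $e_s$ with $s<0$. We work in the semi-infinite wedge space of $V$, with vacuum $|0\rangle=\bigwedge_{s<0}e_s$. All our operators $X$ on $V$ lower $s$ by a bounded amount, and $\widehat X$ denotes the second quantization of $X$, defined up to an additive constant.

For $a\in\frac1k\bZ$, let $\cE_a(z)$ be the normally ordered quantization of $e_s\mapsto e^{z(s-a/2)}e_{s-a}$, plus the constant $\delta_{a,0}/\varsigma(z/k)$. These are the operators of Okounkov and Pandharipande \cite[\S2]{op} with rescaled indices. For $a\neq0$, the boson $J_a=\cE_a(0)$ quantizes multiplication by $u^a$. One has (see \cite[\S2]{op} and \cite[Theorem 14.10]{kac})
\begin{gather}
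[J_a,J_b]=ka\,\delta_{a+b,0},\qquad [J_a,\cE_b(z)]=\varsigma(az)\,\cE_{a+b}(z),\label{eq-comm}\\
\cE_b(z)=\frac1{\varsigma(z/k)}[y^{-b}]\exp\Big(\sum_{c>0}\frac{\varsigma(cz)}{kc}y^cJ_{-c}\Big)\exp\Big(\sum_{c>0}\frac{\varsigma(cz)}{kc}y^{-c}J_c\Big).\label{eq-vertex}
\end{gather}

The connected correlator $\langle Y_1\cdots Y_r\rangle^c$ is the coefficient of $t_1\cdots t_r$ in $\log\langle0|e^{t_1Y_1}\cdots e^{t_rY_r}|0\rangle$. For $r\geq2$ it is unchanged when constants are added to the $Y_j$. Wick's theorem expresses it by one-loop diagrams (compare \cite[\S5]{zh}):
\begin{equation}\label{eq-wick}
\langle\widehat X_1\cdots\widehat X_r\rangle^c=-\sum_{p}\tr\big(\Pi_{p_1p_r}X_{p_r}\cdots\Pi_{p_3p_2}X_{p_2}\Pi_{p_2p_1}X_{p_1}\big).
\end{equation}
Here $p$ runs over the permutations with $p_1=1$. The operator $\Pi_{ij}$ is the projection onto $s>0$ if $i<j$, and minus the projection onto $s<0$ if $i>j$.

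\section{Fermionic Solution of the Flat Recursion}\label{sec-ferm}

Here we construct a sequence of KP tau-functions and show that their connected correlators converge to the solution of \eqref{eq-FR}.

\subsection{Construction of the tau-functions}

We call the fractional part $\sigma=\{s\}$ the \emph{flux} of $e_s$. It takes $k$ equally spaced values in $(0,1)$, and $V$ is the direct sum of the sectors $u^{1/2-\sigma}\bC((u^{-1}))$. With $B_m$ the Bernoulli polynomials, put
\[
b_m(s)=\frac{(-1)^mB_{m+1}(\{s\})}{m(m+1)},\qquad b(s;u)=\sum_{m\geq1}b_m(s)u^{-m},\qquad Ge_s=e^{b(s;u)}e_s .
\]
Let $E(u)=\sqrt{2\pi}\,u^ue^{-u}$. Stirling's formula says that for every Laurent series $P$ in $u^{-1}$,
\begin{equation}\label{eq-G}
G\big(u^{1/2-\sigma}P(u)\big)=\frac{E(u)}{\Gamma(u+\sigma)}P(u).
\end{equation}
Let $\widehat G$ be the exponential of the quantization of $e_s\mapsto b(s;u)e_s$, normalized by $\langle0|\widehat G=\langle0|$. Then
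\[
\tau_k(\mathbf t)=\langle0|\exp\Big(\sum_{a>0}t_aJ_a\Big)\widehat G|0\rangle
\]
is a tau-function of the KP hierarchy in the times $t_{1/k},t_{2/k},\dots$. Define
\[
N_k(\alpha)=\frac1k\,\frac{\partial^n\log\tau_k}{\partial t_{\alpha_1}\cdots\partial t_{\alpha_n}}\Big|_{\mathbf t=0}.
\]
This vanishes unless $|\alpha|\in\bZ$, because $G$ changes $s$ by integers. We extend \eqref{eq-N} by setting $N=0$ for $n=1$.

\begin{Proposition}\label{prop-det}
Fix $n$ and the integer $|\alpha|$. Then $N$ is bounded and continuous, and $N_k(\alpha)=N(\alpha)+O(1/k)$ uniformly in $\alpha\in(\frac1k\bZ_{>0})^n$.
\end{Proposition}

\begin{proof}
For $n=1$ we have $N_k(m)=\frac1k\sum_{-m<s<0}b_m(s)$, and the periodic function $b_m$ has mean zero.

For $n\geq2$ we have $kN_k(\alpha)=\langle\widehat X_1\cdots\widehat X_n\rangle^c$, where $X_j=G^{-1}u^{\alpha_j}G$. By \eqref{eq-G}, the operator $X_j$ changes the flux from $\sigma$ to $\sigma'=\{\sigma-\alpha_j\}$ and multiplies $P$ by $u^{\alpha_j}\Gamma(u+\sigma')/\Gamma(u+\sigma)$. The condition $s<0$ selects the polynomial part of $P$. Hence in every sector
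\[
(\Pi_{ij}P)(u_i)=[u_j^{-1}]\frac{P(u_j)}{u_i-u_j},\qquad |u_1|>\cdots>|u_n|.
\]
Now split the traces in \eqref{eq-wick} according to the flux. This exhibits $N_k(\alpha)$ as the Riemann sum of \eqref{eq-N} over the $k$ values of $\sigma$. The integrand is piecewise polynomial in $(\sigma,\alpha)$ with finitely many pieces, and it jumps only where some $\sigma_j$ does. Both claims follow.
\end{proof}

\subsection{The central vertex as an operator}

For $a\in\frac1k\bZ_{>0}$, define
\begin{equation}\label{eq-T}
\widehat T_a=\sum_{\chi\geq0}a^\chi\,[z^{-1}]\,\frac{\exp(az\cS'(z)/\cS(z))}{\varsigma(z)^{\chi+1}}\,\cE_{a-\chi}(z).
\end{equation}

\begin{Lemma}\label{lem-T}
We have $\widehat T_a\widehat G|0\rangle=0$.
\end{Lemma}

\begin{proof}
We first show that $\widehat T_a$ is a quantization of the shift operator
\[
(T_aF)(u)=\frac{E(u)}{E(u-a)}F(u-a).
\]
This operator lowers $s$ by the amounts $c=a-\chi$, $\chi\in\bZ_{\geq0}$. The coefficient of $e_{s-c/2}$ in $T_ae_{s+c/2}$ is
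\[
[u^{-1}]\ u^{s-c/2-1/2}(u-a)^{-s-c/2-1/2}\frac{E(u)}{E(u-a)}.
\]
Substitute $u=xe^{z/2}$ with $x=a/\varsigma(z)$. Then
\[
u-a=xe^{-z/2},\qquad du=-\frac{a\,dz}{\varsigma(z)^2},\qquad \frac{E(u)}{E(u-a)}=x^ae^{az\cS'(z)/\cS(z)}.
\]
The coefficient becomes $a^\chi[z^{-1}]\,\varsigma(z)^{-\chi-1}e^{az\cS'(z)/\cS(z)}e^{sz}$, as required.

Next let $f_s\in V$ be the expansion of $E(u)/\Gamma(u+1+s)$. Then $f_{s-1}=(u+s)f_s$ and $T_af_s=f_{s-a}$. By \eqref{eq-G} and the first relation, $GV_+$ is spanned by the $f_s$ with $s<0$. So both $u$ and $T_a$ preserve $GV_+$; they are Kac--Schwarz operators \cite{ks}. It follows that $\widehat G|0\rangle$ is an eigenvector of $J_1$ and of $\widehat T_a$, and is killed by their commutator.

Finally, \eqref{eq-comm} and \eqref{eq-T} give $[J_1,\widehat T_a]=a\widehat T_a$. Indeed, the commutator shifts $\chi$ by one, and the term $\chi=0$ disappears because $\cE_{a+1}(z)$ is regular at $z=0$.
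\end{proof}

\subsection{Identification with the flat recursion}

\begin{Theorem}\label{thm-solve}
For every $\alpha\in\Delta_{g,n}$ we have $N(\alpha)=(-1)^n\alpha_1\cdots\alpha_n\,\fv(\alpha)$.
\end{Theorem}

\begin{proof}
On functions of $\mathbf t$ the bosons act by $J_c=\partial/\partial t_c$ and $J_{-c}=kc\,t_c$ for $c>0$. Write $\tau_k=e^{kF}$. By \eqref{eq-vertex},
\[
\frac{\cE_b(z)\tau_k}{k\,\tau_k}=\frac1{z\cS(z/k)}[y^{-b}]\exp\Big(\sum_{c>0}cz\cS(cz)y^ct_c+kF(\mathbf t')-kF(\mathbf t)\Big),
\]
where $t_c'=t_c+k^{-1}z\cS(cz)y^{-c}$. Insert this into Lemma \ref{lem-T} with $a=\alpha_1$, expand $F(\mathbf t')$ by Taylor's formula, and differentiate in $t_{\alpha_2},\dots,t_{\alpha_n}$ at $\mathbf t=0$. The result is
\[
0=\sum\frac{\alpha_1^\chi}{\ell!}\,[z^{\chi+2-h}]\frac{\Phi(\alpha_{L_0},-\beta;z)}{\cS(z/k)}
\prod_{i\in L_0\setminus\{1\}}\alpha_i\cdot\prod_{j=1}^\ell\frac{k^{1-e_j}}{e_j!}N_k(\alpha_{L_j},\beta_j).
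\]
Here $\ell$, $L_j$ and $e_j$ are as in \eqref{eq-FR}, $h=|L_0|+\sum_je_j$, and the vectors $\beta_j\in(\frac1k\bZ_{>0})^{e_j}$ are subject to $\chi=|\alpha_{L_0}|-|\beta|\in\bZ_{\geq0}$.

A nonzero term with $\chi=0$ has $h=2$, $L_0=\{1\}$ and $\beta=(\alpha_1)$, and it equals $N_k(\alpha)$. In the other terms the numbers $|\alpha_{L_j}|+|\beta_j|$ are positive integers with sum $|\alpha|-\chi$. Once these integers are fixed, $k^{1-e_j}\sum_{\beta_j}$ is a Riemann sum for $\int d\beta_j$. For rational $\alpha$, let $k\to\infty$ through multiples of the common denominator. Proposition \ref{prop-det} gives
\begin{equation}\label{eq-recN}
N(\alpha)=-\sum_{\chi\geq1}\frac1{\ell!}\int\alpha_1^\chi A(\alpha_{L_0},-\beta)\prod_{i\in L_0\setminus\{1\}}\alpha_i\cdot\prod_{j=1}^\ell\frac{N(\alpha_{L_j},\beta_j)}{e_j!}\,d\beta_j .
\end{equation}
Both sides are continuous on each cell of the arrangement of hyperplanes $|\alpha_L|\in\bZ$, and rational points are dense in every cell. So \eqref{eq-recN} holds for all $\alpha$ with $|\alpha|\in\bZ$.

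By induction on $|\alpha|$, equation \eqref{eq-recN} and the vanishing property of $A$ show that $N(\alpha)=0$ unless $\alpha$ belongs to some $\Delta_{g,n}$. Then \eqref{eq-recN} is exactly the recursion \eqref{eq-FR} for the function $(-1)^{|\alpha|}N(\alpha)/\prod_i\alpha_i$. Since $|\alpha|\equiv n\bmod2$, the theorem follows.
\end{proof}

\section{Continuity of the Volume}\label{sec-cont}

By Theorems \ref{thm-sa} and \ref{thm-solve}, formula \eqref{eq-main} holds at rational points without integer entries. Its right-hand side is continuous away from integer entries, so Theorem \ref{thm-formula} follows from Theorem \ref{thm-cont}. We prove the latter by showing that no mass escapes to infinity as $\alpha$ varies.

Let $\alpha$ range over a compact subset $\cK$ of the domain in Theorem \ref{thm-cont}. In this section the positive constants $C$ and $C'$ depend only on $\cK$, and all surfaces have area at most $1$.

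\subsection{Long edges of Delaunay triangulations}

Every flat surface has a Delaunay triangulation \cite{ms,ve}, that is, one in which the two angles opposite to each edge have sum at most $\pi$.

\begin{Lemma}\label{lem-needle}
Suppose that a triangle of a Delaunay triangulation has longest side $L\geq C$. Then two of its angles are $\frac\pi2+O(L^{-2})$, and its other sides have lengths $L+O(L^{-1})$ and $O(L^{-1})$.
\end{Lemma}

\begin{proof}
A triangle of area at most $1$ with a side of length at least $L$ has smallest angle $O(L^{-2})$. Its largest angle is therefore at least $\frac\pi2-O(L^{-2})$. It suffices to show that the largest angle $\omega$ of the given triangle is at most $\frac\pi2+O(L^{-2})$.

Cross its longest side $e$. In the next triangle the angle opposite to $e$ is at most $\pi-\omega$. If $e$ is a longest side of that triangle too, we are done. Otherwise the longest side of that triangle makes an angle $O(L^{-2})$ with $e$, so its largest angle is at least $\omega-O(L^{-2})$, and we repeat the argument there. The lengths strictly increase, so the process stops within $3D$ steps.
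\end{proof}

We measure the holonomy by two functions. Let $\|\rho\|$ be the maximum of $|1-\rho(c)|$ over the simple cycles $c$ of $\sG$. Let $\Lambda(\rho)$ be the maximum of $1$ and of $|1-\rho(c)|^{-1}$ over the simple cycles that do not separate the surface. We have
\begin{equation}\label{eq-hol}
\int\|\rho\|^{-3}d\rho\leq C,\qquad \int_{\Lambda>t}d\rho\leq\frac Ct\quad(t\geq1).
\end{equation}
Indeed, the holonomies along a basis of homology are independent and uniformly distributed, which gives the first bound when $2g\geq4$. If $g\leq1$, then $\cK$ contains no integer vector and $\|\rho\|$ is bounded below. The second bound holds because the holonomy of a nonseparating cycle is uniformly distributed.

\subsection{The measure of the thin part}

\begin{Proposition}\label{prop-thin}
For small $\eps$, the surfaces that have a Delaunay triangulation whose shortest edge has length in $[\eps/2,\eps]$ form a set of $\nu_\alpha$-measure at most $C\eps^{1/C'}$.
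\end{Proposition}

\begin{proof}
\emph{Step 1: tubes.} Put $\eta=1/(48D)$. For at least one of the numbers $R=\eps^{-\eta^j}$, $0\leq j\leq3D$, no edge has length in $(R^\eta,R]$. Call the edges longer than $R$ \emph{long}, and the others \emph{short}. There are boundedly many choices for $j$, the combinatorial triangulation, its long edges and its shortest edge $e$. Fix them, and let $\Omega_\rho\subset\ker\partial_\rho$ be the corresponding set of surfaces.

By Lemma \ref{lem-needle}, all edges have length at most $C/\eps$, and each triangle has zero or two long sides. So the long edges form disjoint cycles of $\sG$, which we call \emph{tubes}. Let $z$ be a long edge of a tube $c$. Then $|1-\rho(c)|=O(|z|^{-2})$. Every short side of the tube has length $O(|z|^{-1})$ and is perpendicular to $z$ up to an angle $O(|z|^{-2})$. A tube has short sides on both of its boundaries, since otherwise some cone angle would be $O(R^{-2})$. A tube with exactly two triangles is called \emph{simple}.

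\smallskip
\emph{Step 2: integration over the long edges.} Call a frame $H$ \emph{adapted} if each tube either is a root or has exactly one edge $z_j$ outside $H$. Assume that no root passes through a simple tube other than itself. We claim that, for fixed values of the short coordinates, the possible vectors $(z_j)$ form a set of measure at most $C|\log\eps|^D$.

Contract each tube that is not a root to a point. If this point is not on a root, then one of its short sides leads towards the root, and we choose another one. If it is on a root, then the tube has at least three short sides, and we choose one outside the root. The chosen side $w_j$ either is a coordinate or leads into a subtree of $H$. In the second case, the closing equations of that subtree express $w_j$ through the short coordinates and the $z_i$ of the tubes inside the subtree. Given $w_j$, Step 1 confines $z_j$ to a set of area at most
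\[
C\int_R^{C/\eps}L^{-2}\cdot L\,dL\leq C|\log\eps|.
\]
The dependence among the $z_j$ is triangular, so Fubini's theorem proves the claim.

\smallskip
\emph{Step 3: the case $\Lambda(\rho)\leq R^{1/4}$.} Now every tube separates the surface. Hence no other simple cycle passes through a simple tube, since it would cross the tube exactly once.

Each component of $\sG\setminus e$ contains a closed walk of bounded length whose holonomy is at distance at least $1/(C\Lambda)$ from $1$. This is clear if the component contains a nonseparating cycle. Otherwise it is a disc, bounded either by the loop $e$ or by the two sides of an edge $e$ with distinct endpoints. By Gauss--Bonnet, the sum of $1-\alpha_i$ over its interior cone points is at least $\frac12$ in the first case, and is the sum of the $\alpha_i$ at the endpoints of $e$ in the second. So some interior point has $1/C\leq\alpha_i\leq1-1/C$, and we walk around it.

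In each component choose a spanning tree that contains all but one edge of every tube, and add an edge whose fundamental cycle $c$ has $|1-\rho(c)|\geq1/(C\Lambda)$. This is an adapted frame with at most two roots, and $e$ is a coordinate. By \eqref{eq-frame}, Step 2 and $\eps\leq1/R$,
\begin{equation}\label{eq-B}
\mu_\rho(\Omega_\rho)\leq C\Lambda^4\eps^2R^{2D\eta}|\log\eps|^D\leq CR^{-1}R^{2D\eta}|\log\eps|^D.
\end{equation}

\smallskip
\emph{Step 4: a bound for all $\rho$.} We show that
\begin{equation}\label{eq-A}
\mu_\rho(\Omega_\rho)\leq C\|\rho\|^{-2}R^{2D\eta}|\log\eps|^D.
\end{equation}
Choose a spanning tree of $\sG$ that contains all but one edge of every tube, and let $C_0$ be a large constant. If some tube $c$ has $|1-\rho(c)|\geq\|\rho\|/C_0$, take it as the root and apply Step 2. Otherwise take as the root a fundamental cycle $c$ with $|1-\rho(c)|\geq\|\rho\|/C$, where this $C$ is independent of $C_0$. The argument of Step 2 applies to all tubes except the simple ones through which $c$ passes. We integrate over those first, keeping all other coordinates fixed.

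Cut such a tube along its coordinate edge $z$. It becomes a quadrilateral with a diagonal $z'$ and short sides $w,w'$, where we may assume $|w'|\leq|w|$. Its closing equation is $w'=w-\kappa z$, where $|\kappa|\leq\|\rho\|/C_0$ is the distance of its holonomy from $1$. Put
\[
t=z/w,\qquad\lambda=w'/w=1-\kappa t,\qquad\Delta=|z'|^2-|z|^2.
\]
The two angles opposite to $z$ have cosines
\[
\frac{\Delta+|w|^2}{2|z'||w|},\qquad\frac{\Delta+|w'|^2}{2|z'||w'|},
\]
and the Delaunay condition says that their sum is nonnegative. Together with the same condition for $z'$, this gives $|\Delta|\leq|w||w'|$. Hence $|\operatorname{Re}t|\leq C$. It also follows that the two cosines differ by at most $(|w|-|w'|)/|z'|\leq2|\kappa|$. The two angles are alternate angles at the diagonal and are close to $\frac\pi2$, so $|\arg\lambda|\leq C|\kappa|$. Moreover $|w|^2\leq C/|t|$ and $|t|\leq C\eps^{-2}$.

In the integral $\int\boldsymbol\delta(\partial_\rho x)dx$, replace each such $z_j$ by $t_j$, so that $d^2z_j=|w_j|^2d^2t_j$. For fixed $t_j$, the closing equations along $c$ form a cyclic bidiagonal system for the short edges of $c$. Its determinant has modulus $|P-\rho(c)^{\pm1}P'|$, where $P$ and $P'$ are complementary products of the $\lambda_j$. For $a,b>0$ one has $|a-be^{\ii\varphi}|^2\geq ab\,|1-e^{\ii\varphi}|^2$. If $C_0$ is large enough, the bounds on $\arg\lambda_j$ therefore give
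\[
|P-\rho(c)^{\pm1}P'|^2\geq C^{-1}\|\rho\|^2\prod_j|\lambda_j|.
\]
So the integral over these tubes and the edges of the frame is at most
\[
C\|\rho\|^{-2}\prod_j\int\frac{d^2t}{|t|\,|1-\kappa_jt|},
\]
where $t$ ranges over $|\operatorname{Re}t|\leq C$, $|t|\leq C\eps^{-2}$. The integrand is at most $|t|^{-1}+|t-\kappa_j^{-1}|^{-1}$, with the second term absent if $\kappa_j=0$. Each integral is thus $O(|\log\eps|)$. This proves \eqref{eq-A}.

\smallskip
\emph{Step 5: integration over $\rho$.} By \eqref{eq-hol} and H\"older's inequality, the integral of $\|\rho\|^{-2}$ over $\{\Lambda>R^{1/4}\}$ is $O(R^{-1/12})$. Use \eqref{eq-A} on this set and \eqref{eq-B} on its complement. The total is at most $CR^{-1/24}|\log\eps|^D$, and $R\geq\eps^{-\eta^{3D}}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-cont}}

Let $Z$ be the set of surfaces with angles in $\cK$ that have a Delaunay triangulation with all edges of length at least $\eps$ and with $\|\rho\|\geq\eps'$. These edges have length at most $C/\eps$.

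The triangles cannot degenerate in a limit of such surfaces. A degenerate triangle would have an angle $\pi$. By the Delaunay condition its neighbour across the longest side would be degenerate too, with a strictly longer side, and this cannot continue forever. Hence $Z$ is compact.

Summing Proposition \ref{prop-thin} over dyadic scales and using \eqref{eq-frame} and \eqref{eq-hol}, we see that the complement of $Z$ has $\nu_\alpha$-measure at most $C\eps^{1/C'}+C\eps^{-2D}\eps'$. This can be made arbitrarily small, uniformly in $\alpha\in\cK$.

If $\varphi$ is a continuous function with compact support on the space of flat surfaces with nontrivial holonomy, then $\int\varphi\,d\nu_\alpha$ is finite and continuous in $\alpha$. This follows from \eqref{eq-frame} and a partition of unity, since the surfaces of area exactly $1$ form a null set. Taking $0\leq\varphi\leq1$ with $\varphi=1$ on $Z$, we obtain $\Vol$ as a uniform limit of continuous functions on $\cK$. \qed

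\section{Large Genus Asymptotics}\label{sec-asymp}

In this section we expand $\widehat G$ in Fourier modes of the flux and show that two terms of the expansion dominate.

\subsection{Fourier expansion in the flux}

The Fourier series of the Bernoulli polynomials gives
\begin{equation}\label{eq-Gfourier}
\widehat G=\exp\Big(\sum_{m\geq1}\sum_{l\in\bZ\setminus\{0\}}c_{m,l}\,\cE_{-m}(2\pi\ii l)\Big),\qquad
c_{m,l}=\frac{(-1)^{lm}\,\Gamma(m)}{(-2\pi\ii l)^{m+1}}.
\end{equation}
The operators in the exponent commute, because $m$ and $l$ are integers. For $a\in\mathbb Q^r$ with sum zero, put
\[
K(a;l)=\lim_{k\to\infty}\frac1k\big\langle\cE_{a_1}(2\pi\ii l_1)\cdots\cE_{a_r}(2\pi\ii l_r)\big\rangle^c.
\]
For $r=1$ this is $1/(2\pi\ii l_1)$.

\begin{Lemma}\label{lem-K}
For $r\geq2$ the limit exists and extends continuously to real $a$. It satisfies $|K(a;l)|\leq(r-1)!\,|a_r|$, and it vanishes unless $a_j+\cdots+a_r<0$ for all $j\geq2$.
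\end{Lemma}

\begin{proof}
Each of the $(r-1)!$ traces in \eqref{eq-wick} is a sum of numbers of modulus one over an interval of values of $s$. After division by $k$ it tends to an integral, which is continuous in $a$. The last operator has to move a negative index to a positive one, so the interval has length at most $|a_r|$. If $a_j+\cdots+a_r>0$, then every product of expectation values in the connected correlator has a factor containing a state of negative energy. So $K=0$ in that case, and also in the case of equality by continuity.
\end{proof}

\begin{Proposition}\label{prop-fourier}
For $\alpha\in\Delta_{g,n}$,
\begin{equation}\label{eq-fourier}
N(\alpha)=\sum_{r\geq1}\frac1{r!}\sum_{\substack{m_1+\cdots+m_r=D\\ l_1,\dots,l_r\neq0}}\ \prod_{b=1}^rc_{m_b,l_b}\sum_{f}K(a;l)\prod_{i=1}^n2\ii\sin(\pi l_{f(i)}\alpha_i),
\end{equation}
where $f$ runs over all maps $\{1,\dots,n\}\to\{1,\dots,r\}$, and $a_b=\sum_{f(i)=b}\alpha_i-m_b$. The sum over $f$ is invariant under permutations of the pairs $(m_b,l_b)$.
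\end{Proposition}

\begin{proof}
Expand $\log\tau_k$ by \eqref{eq-Gfourier}. In each correlator
\[
\big\langle J_{\alpha_1}\cdots J_{\alpha_n}\,\cE_{-m_1}(2\pi\ii l_1)\cdots\cE_{-m_r}(2\pi\ii l_r)\big\rangle^c
\]
move the bosons to the right using \eqref{eq-comm}. This produces the sum over $f$. The correlator is symmetric in the pairs, since the corresponding operators commute. By \eqref{eq-wick} it is $O(k)$ uniformly in $l$, so we may pass to the limit term by term. This proves the statement for rational $\alpha$, and the general case follows by continuity.
\end{proof}

\subsection{Proof of Theorem \ref{thm-asymp}}

For $n=1$ the theorem follows from Corollary \ref{cor-one}, which is proved independently in \S\ref{sec-eg}. Let $n\geq2$. By Theorem \ref{thm-cont} we may perturb $\alpha$, halving $\delta$ if necessary, so that it has no integer entry. From now on constants depend only on $\delta$, and $g$ is large. We have to estimate
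\[
\Theta=\frac{\pi^2}2D\,\alpha_1\cdots\alpha_n\Vol(\alpha)=(-1)^{g-1}\frac{2\pi^2(2\pi)^D}{\Gamma(D)}\cdot\frac{N(\alpha)}{\prod_i2\sin\pi\alpha_i}.
\]
Insert \eqref{eq-fourier}. The two terms with $r=1$ and $l_1=\pm1$ contribute $\frac12$ each.

\smallskip
\emph{Step 1: ordering the pairs.} Put $x_b=m_b/(D|l_b|)$. By the symmetry in Proposition \ref{prop-fourier}, we may evaluate each sum over $f$ with the pairs arranged so that
\[
1\geq x_1\geq x_2\geq\cdots\geq x_r .
\]
Put $M_j=m_j+\cdots+m_r$, and call $f$ \emph{admissible} if $\sum_{f(i)\geq j}\alpha_i<M_j$ for all $j\geq2$. By Lemma \ref{lem-K}, only admissible maps contribute, and the contribution of $(m,l)$ to $\Theta$ is at most
\begin{equation}\label{eq-term}
\frac{C\,m_r}{\Gamma(D)}\prod_{b=1}^r\frac{\Gamma(m_b)}{|l_b|^{m_b+1}}\sum_{f\text{ admissible}}\ \prod_{i=1}^n\Big|\frac{\sin\pi l_{f(i)}\alpha_i}{\sin\pi\alpha_i}\Big|.
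\end{equation}
Call an index $i$ \emph{large} if $\alpha_i>1$. For a large index we bound the ratio of sines by $|l_{f(i)}|$. There are at most $1/\delta$ other indices, and for them the ratio is at most $1/\delta$.

\smallskip
\emph{Step 2: the sum over $f$.} Let $n_j$ be the number of large indices with $f(i)\geq j$. Admissibility and the hypothesis on $\alpha$ give
\[
n_j\leq M_j-1,\qquad(1+\delta)n_j\leq M_j+1.
\]
These inequalities hold for $j=1$ too, since $M_1=|\alpha|=2g-2+n$. Adding them, we get $n_j\leq\theta M_j$ with $\theta=2/(2+\delta)$. Since the $x_b$ are nonincreasing and at most $1$, summation by parts yields
\begin{equation}\label{eq-abel}
\prod_{i\text{ large}}x_{f(i)}\geq\prod_bx_b^{\theta m_b}.
\end{equation}
Now $\sum_b|l_b|x_b=1$. So the sum over $f$ in \eqref{eq-term} is at most
\[
(r/\delta)^{1/\delta}\Big(\sum_b|l_b|x_b\Big)^{n_1}\prod_bx_b^{-\theta m_b}\leq C^r\prod_bx_b^{-\theta m_b}.
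\]
Stirling's formula and $D\leq r\prod_bm_b$ give $\prod_b\Gamma(m_b)\leq C^r\,\Gamma(D)\prod_b(m_b/D)^{m_b}$. With $\gamma=(1-\theta)/2$, the expression \eqref{eq-term} is therefore at most
\begin{equation}\label{eq-term2}
C^rm_r\prod_{b=1}^r|l_b|^{-1}x_b^{2\gamma m_b}.
\end{equation}

\smallskip
\emph{Step 3: the tail.} Call a pair $(m,l)$ \emph{minor} if $x=m/(D|l|)\leq\frac12$. Only the first pair can fail to be minor. In that case $|l_1|=1$, and $m_1$ is determined by the other pairs. Let $M$ be the sum of the $m_b$ over the minor pairs, and put $w=\lceil2/\gamma\rceil$. A minor pair satisfies $x^{2\gamma m}\leq C\,4^{-\gamma m}x^{2\gamma\min(m,w)}$. Hence
\[
\sum_{(m,l)\text{ minor}}m\,|l|^{-1}x^{2\gamma m}D^{\gamma\min(m,w)}\leq CD^{-\gamma}\sum_{m,l}m^{1+w}4^{-\gamma m}|l|^{-1-2\gamma}\leq CD^{-\gamma}.
\]
If $M\geq w$, then the last pair is minor, and the numbers $\min(m_b,w)$ over the minor pairs add up to at least $w$. By \eqref{eq-term2}, all terms with $M\geq w$ together contribute at most
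\[
CD^{-\gamma w}\sum_{j\geq1}(CD^{-\gamma})^j=O(D^{-2}).
\]

\smallskip
\emph{Step 4: the remaining terms.} The terms with $M=0$ are the two main terms. Let $1\leq M<w$. Then $(m_1,l_1)=(D-M,\pm1)$, there are boundedly many choices for $m_2,\dots,m_r$, and
\[
\prod_b\Gamma(m_b)\leq CD^{-M}\Gamma(D).
\]
Apply the argument for \eqref{eq-abel} to the numbers $m_b/(w|l_b|)\leq1$ with $b\geq2$. It bounds the product of ratios of sines in \eqref{eq-term} by $C\prod_{b\geq2}|l_b|^{\theta m_b}$, so the sums over $l_2,\dots,l_r$ converge. There are $O(D^{n_2})$ maps $f$ with a given value of $n_2$, and they contribute $O(D^{n_2-M})$. Since $n_2\leq M-1$, we conclude that $\Theta=1+O(D^{-1})$.

If all $\alpha_i>2$, then $n_2<M/2$, and the terms with $M\geq2$ contribute $O(D^{-2})$. For $M=1$ we have $r=2$, $f\equiv1$ and $a=(1,-1)$, so
\[
K(a;l)=\int_{-1/2}^{1/2}e^{2\pi\ii(l_1+l_2)s}ds=\delta_{l_1+l_2,0}.
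\]
The ratio of these terms to the main terms is $2\pi\ii\,c_{D-1,1}c_{1,-1}/c_{D,1}=-1/(D-1)$. This proves the second assertion. \qed

\section{Example: Surfaces with One or Two Cone Points}\label{sec-eg}

We finish with a family in which \eqref{eq-N} reduces to a single coefficient. Let $g\geq1$ and $\alpha=(1-\eps,\,2g-1+\eps)$ with $0<\eps<1$. If $P_1$ and $P_2$ denote the two Laurent series in \eqref{eq-N}, then
\[
N(\alpha)=\int_0^1\sum_{j\geq1}j\,[u^j]P_1\cdot[u^{-j}]P_2\,d\sigma .
\]
For $\sigma>1-\eps$ the series $P_1$ has no positive powers of $u$. For $\sigma<1-\eps$ it is $u+O(1)$. By \eqref{eq-G},
\begin{equation}\label{eq-two}
N(\alpha)=[u^{-2g}]\int_0^{1-\eps}\exp\big(b(\sigma+\eps;u)-b(\sigma;u)\big)\,d\sigma .
\end{equation}

\subsection{Flat tori}

For $g=1$, formula \eqref{eq-two} gives $N(\alpha)=-\frac1{24}\eps^2(1+\eps)(1-\eps)^2$. Thus
\[
\fv(1-\eps,1+\eps)=-\frac{\eps^2(1-\eps)}{24},\qquad
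\Vol(1-\eps,1+\eps)=\frac{\pi^2\eps^2(1-\eps)}{12\sin^2\pi\eps}.
\]
As a check, the recursion \eqref{eq-FR} with $\alpha_1=1+\eps$ has two nonzero terms, $-\frac1{24}(1+\eps)\eps^2$ and $\frac1{12}\eps^3$. Their sum is the above value of $\fv$.

\subsection{Proof of Corollary \ref{cor-one}}

Write $b'(\sigma)=\sum_{m\geq1}(-1)^mB_m(\sigma)u^{-m}/m$ for the derivative of $b(\sigma;u)$ on $[0,1]$. Since $b$ takes the same value at both endpoints, \eqref{eq-two} gives
\[
N(\alpha)=\frac{\eps^2}2[u^{-2g}]\Big(\int_0^1b'(\sigma)^2d\sigma-b'(0)-b'(1)\Big)+O(\eps^3).
\]
We use the classical identities
\[
\int_0^1B_i(\sigma)B_j(\sigma)\,d\sigma=(-1)^{i-1}\frac{i!\,j!}{(i+j)!}B_{i+j},\qquad
\sum_{j=0}^{2g-2}(-1)^jj!\,(2g-2-j)!=\frac{(2g-1)!}{g},
\]
where $i,j\geq1$ in the first one. They give
\[
N(\alpha)=-\frac{(2g-1)B_{2g}}{4g^2}\,\eps^2+O(\eps^3).
\]
For $g\geq2$, Theorems \ref{thm-formula} and \ref{thm-cont} allow us to let $\eps\to0$, and we obtain $\Vol(1,2g-1)=\zeta(2g)/(2\pi^2g^2)$. The corollary now follows from \eqref{eq-marked}. \qed

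\begin{Remark}
For a single cone point, the last factor in Theorem \ref{thm-asymp} is exactly $\zeta(2g)\big(1-\frac1{2g}\big)$. This agrees with the expansion $1-D^{-1}+O(D^{-2})$ found for $n\geq2$ in \S\ref{sec-asymp}.
\end{Remark}

\end{document}
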